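# Free actions of Qd(p) on products of two spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an odd prime $p$, the group $\mathrm{Qd}(p)=(\mathbb Z/p)^2\rtimes SL_2(p)$ has rank two, but the known constructions of free actions on products of two spheres do not apply to it. We prove that it acts freely and piecewise linearly on $S^{p^2-2}\times S^{2p(p-1)-1}$. The existence of the action up to homotopy is reduced to two equations in connective K-theory, and these are controlled by the abelian centric $p$-subgroups.

---

The *rank* of a finite group is the largest rank of an elementary abelian subgroup. Swan [Sw1] showed that each group of rank one acts freely on a finite complex homotopy equivalent to a sphere. Benson and Carlson [BC] conjectured the analogous statement for groups of rank $k$ and products of $k$ spheres. In rank two, Adem and Smith [AS] proved this for $p$-groups, and for simple groups other than $PSL_3(p)$ with $p$ odd. Jackson [J] extended it to all groups of rank two which do not $p'$-involve
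$$\mathrm{Qd}(p)=(\mathbb Z/p)^2\rtimes SL_2(p)$$
for any odd prime $p$.

These constructions start from an action on one sphere with isotropy of rank one. Ünlü [U] showed that $\mathrm{Qd}(p)$ has no such action on a finite complex. Okay and Yalçın [OY] ruled out the corresponding spherical fibrations, and also free actions on finite complexes homotopy equivalent to $S^n\times S^n$. Whether $\mathrm{Qd}(p)$ acts freely on some product of two spheres, even up to homotopy, has remained a test question for the subject [HY, Example 5.13]. We answer it for all odd primes.

**Theorem A.** *For every odd prime $p$, the group $\mathrm{Qd}(p)$ acts freely and piecewise linearly on $S^{p^2-2}\times S^{2p(p-1)-1}$.*

This is proved as Theorem 4.4. Proposition B below resembles the idea of Broto, Castellana, Grodal, Levi and Oliver [BCGLO] that a $p$-local structure can be constructed, and its axioms checked, on a small controlling family of centric subgroups. They did this for fusion and linking systems.

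In a range of dimensions, an odd sphere can be replaced by an infinite loop space of the image-of-$J$ spectrum. An action on such a space is specified by an equation in the Adams summand $\ell$ of connective K-theory. The following statement, a consequence of Proposition 2.1, says where such equations can be checked.

**Proposition B.** *A class of positive even degree in $\ell^*(B\mathrm{Qd}(p))$ is zero if it restricts to zero on each abelian centric $p$-subgroup.*

We solve two such equations in degrees so low that the approximation reaches the dimension of the product. This leads to the homotopy version of Theorem A, restated as Theorem 3.3.

**Theorem C.** *For $p$ odd, there is a finite free $\mathrm{Qd}(p)$-complex homotopy equivalent to $S^{p^2-2}\times S^{2p(p-1)-1}$.*

The chain complex which we realize is of the kind introduced in [BC]. The passage to a manifold in Section 4 follows the plan of Madsen, Thomas and Wall [MTW], with the help of Weiss's visible $L$-theory [We]. We do not claim that the action is smoothable.

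The following notation is fixed throughout.

- $p$ is an odd prime, $V=\mathbb F_p^2$, $\Gamma=SL_2(p)$, and $G=V\rtimes\Gamma$.
- $h=(p-1)/2$, $\ a=(p^2-1)/2$, $\ b=p(p-1)$, and $q=2(p-1)$. Thus $2b+q=4a$.
- $n=2a-1$, $\ m=2b-1$, and $d=n+m$. Thus $n<m$, $\ n\equiv m\equiv3 \pmod 4$, and $d\equiv2\pmod 4$.
- $\mathcal P^1$ is the first Steenrod power.
- $G$-spaces and $G$-spectra are meant in the Borel sense, as families over $BG$. Fibres and limits are homotopy fibres and limits.

## 1. Background on Qd(p) and its cohomology

We regard $G$ as a group of affine transformations of $V$. Let $U,T\le\Gamma$ be the upper unitriangular and the diagonal subgroups. Then $P=VU$ is a Sylow $p$-subgroup of $G$. It is extraspecial of order $p^3$ and exponent $p$, with centre $Z=C_V(U)$, and $N_G(P)=PT$.

Let $\mathcal A$ be the set of the $p+1$ subgroups of order $p^2$ in $P$, and put $A_0=ZU\in\mathcal A$. The centric subgroups of the fusion system of $G$ are $P$ and the members of $\mathcal A$. Of these, only $P$ and $V$ are radical. So a cohomology class of $P$ is *stable* (extends to $G$) exactly when it is $T$-invariant and its restriction to $V$ is $\Gamma$-invariant.

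Call an element of order $p$ in $G$ a *shear* if it fixes a point of $V$. The shears in $P$ are the elements of $A_0\smallsetminus Z$. Each $A\in\mathcal A$ other than $A_0$ acts simply transitively on $V$.

Choose linear characters $\lambda_1,\lambda_2$ of $P$ with kernels $A_0$ and $V$, and an irreducible representation $\gamma$ of dimension $p$. Let $y_1,y_2,c\in H^*(P;\mathbb Z)$ be their Euler classes, and set
$$f_1=(y_1c)^h,\qquad f_2=y_2^{\,a-p+1}(y_2^{p-1}-y_1^{p-1}),\qquad g_0=c^{p-1}+y_1^{\,b}.$$
Then $g_0$ has degree $2b$. The classes $f_1,f_2$ have degree $2a$, and are the Euler classes of
$$R_1=h(\lambda_1+\gamma),\qquad R_2=(a-p+1)\lambda_2+\sum_{i=1}^{p-1}\lambda_2\lambda_1^i .$$

For $A\in\mathcal A$, put $y=y_1|_A$ if $A\ne A_0$, and $y=y_2|_A$ if $A=A_0$. Let $z$ be the Euler class of a constituent of $\gamma|_A$. Then $c|_A=\tilde z:=z^p-y^{p-1}z$, and $\mathcal P^1\tilde z=-y^{p-1}\tilde z$. Our classes restrict as follows:
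$$\begin{array}{c|ccc} & f_1&f_2&g_0\\ \hline A\ne A_0&(y\tilde z)^h&0&\tilde z^{p-1}+y^b\\ A=A_0&0&y^a&\tilde z^{p-1}\end{array}\tag{1}$$
In particular, $f_1+f_2$ and $g_0$ restrict to coprime polynomials on each $A\in\mathcal A$.

**Lemma 1.1.** *The integral classes $f_1,f_2$ and the mod $p$ reduction of $g_0$ are stable.*

*Proof.* The element $\mathrm{diag}(t,t^{-1})$ acts on $Z$, $P/A_0$ and $P/V$ by $t$, $t^{-1}$ and $t^2$. So it multiplies $y_1$ by $t^{-1}$ and $y_2$ by $t^2$. It carries $\gamma$ to $\psi^t\gamma$, and so multiplies $c$ by $t^p$, for an integer lift of $t$. Since $py_i=0$ and $(p-1)\mid a$, the three classes are $T$-invariant.

On $V$, the polynomials $y\tilde z$ and $\tilde z^{p-1}+y^b$ are Dickson's invariants of $SL_2(p)$. ∎

We need the following part of the computations of Lewis [L] and of Tezuka and Yagita [TY]. In $H^*(P;\mathbb Z)$ one has $y_1^py_2=y_1y_2^p$, and therefore
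$$f_1f_2=0.\tag{2}$$
There are classes $w_1,w_2$ of degree 3 such that
$$H^{\rm odd}(P;\mathbb Z)=\mathbb F_p[y_1,y_2,c]\{w_1,w_2\}\big/(y_1w_2-y_2w_1,\ y_1^pw_2-y_2^pw_1),$$
and the Milnor operation $Q_1$ sends $w_i$ to $y_ic$.

**Lemma 1.2.** *If $0\ne w\in H^{\rm odd}(P;\mathbb Z)$, then $Q_1w|_A\neq0$ for some $A\in\mathcal A$.*

*Proof.* By the presentation, $Q_1$ identifies $H^{\rm odd}(P;\mathbb Z)$ with the ideal $(y_1c,y_2c)$ of $\mathbb F_p[y_1,y_2,c]/(y_1^py_2-y_1y_2^p)$. This ring embeds in $\prod_{A\in\mathcal A}\mathbb F_p[y,\tilde z]$. ∎

Finally, let $H$ be a finite group with periodic cohomology, of period dividing $k+1\ge4$. A *Swan complex* is a free $k$-dimensional $H$-complex homotopy equivalent to $S^k$. Each generator of $H^{k+1}(H;\mathbb Z)\cong\mathbb Z/|H|$ is the $k$-invariant of a Swan complex [Sw1]. By Wall [W1], some generator is realized by a finite Swan complex in each of two cases:

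- $k+1$ is a multiple of twice the period;
- all Sylow subgroups of $H$ are cyclic.

The period of $\Gamma$ is $\mathrm{lcm}(4,p-1)$. It divides both $a$ and $2b$.

## 2. Centric subgroups detect connective K-theory

Let $\ell$ be the Adams summand of $p$-completed connective complex K-theory. It is a commutative ring spectrum with $\pi_*\ell=\mathbb Z_p[v]$, where $|v|=q$. Fix a complex orientation, with Euler classes $e(-)$.

For $x\in\ell^{2i}(BH)$, we write $\hat x$ and $\bar x$ for its images in cohomology with coefficients in $\mathbb Z_p$ and $\mathbb F_p$. If $u\in H$ has order $p$, then $x$ determines an element of $K^0(B\langle u\rangle;\mathbb Z_p)=R(\langle u\rangle)\otimes\mathbb Z_p$. We write $x(u)$ for the value of its character at $u$. Note that $e(R)(u)=0$ exactly when $R^u\ne0$.

**Proposition 2.1.** *Let $x\in\ell^{2i}(BG)$ with $i>0$. Assume that $x(u)=0$ for all $u$ of order $p$, and that $\bar x|_A=0$ for all $A\in\mathcal A$. Then $x=0$.*

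*Proof.* By the transfer, it suffices to show that $x|_P=0$. Its image in $K^0(BP;\mathbb Z_p)=R(P)\otimes\mathbb Z_p$ has zero character. So $x|_P$ is killed by a power of $v$.

Suppose $x|_P\ne0$. Choose $k\ge0$ such that $x'=v^kx|_P\ne0$ and $vx'=0$. The cofibre sequence $\Sigma^q\ell\xrightarrow{v}\ell\to H\mathbb Z_p$ shows that $x'$ is the coboundary of a nonzero class $w\in H^{\rm odd}(P;\mathbb Z)$. The first $k$-invariant of $\ell$ reduces to a unit multiple of $Q_1$, so $\bar x'$ is a unit multiple of $Q_1w$.

By Lemma 1.2, $\bar x'|_A\ne0$ for some $A$. This contradicts the hypothesis if $k=0$, and contradicts $\bar v=0$ if $k>0$. ∎

Let $\psi$ be the Adams operation $\psi^{1+p}$ on $\ell$. There is a map $\theta\colon\ell\to\Sigma^q\ell$ with $v\theta=\psi-1$, whose fibre is the connective image-of-$J$ spectrum $j$. We use two standard facts (see [Rav] for the second).

- **(J1)** The composite of $\theta$ with reduction to $\Sigma^qH\mathbb F_p$ is $\kappa\mathcal P^1$ for some integer $\kappa$. Indeed, $\mathcal P^1$ spans $H^q(\ell;\mathbb F_p)$.
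- **(J2)** The map $\pi_i^s\otimes\mathbb Z_p\to\pi_ij$ is onto for all $i$, and injective for $i<2b-2$. For $i=2b-2$ its kernel is $\mathbb Z/p$, generated by $\beta_1$.

Let $\xi$ be a virtual complex representation of $G$ of dimension $i>0$. The Thom class gives an equivalence of $G$-spectra $\ell\wedge S^\xi\simeq\Sigma^{2i}\ell$. Hence $\psi\wedge 1$ and $\theta\wedge1$ induce operators
$$\psi_\xi\colon\ell^{2i}(BG)\to\ell^{2i}(BG),\qquad\theta_\xi\colon\ell^{2i}(BG)\to\ell^{2i+q}(BG),$$
with $v\theta_\xi=\psi_\xi-1$. Let $w(\xi)\in H^q(G;\mathbb F_p)$ be the sum of the $(p-1)$st powers of the Chern roots of $\xi$. It is additive in $\xi$.

**Lemma 2.2.** *Let $x\in\ell^{2i}(BG)$, and let $u\in G$ have order $p$.*

(a) *If $x(u)=0$ or $\dim\xi^u=0$, then $(\theta_\xi x)(u)=0$.*

(b) $\overline{\theta_\xi x}=\kappa\,(\mathcal P^1\bar x-w(\xi)\bar x)$.

*Proof.* (a) Restrict to $\langle u\rangle$. Since $u^{1+p}=u$, and since $\psi$ and the Thom classes are multiplicative, we have $(\psi_\xi x)(u)=r(\xi)\,x(u)$. Here $r$ is a homomorphism from the additive group $R(\langle u\rangle)$ to $\mathbb Z_p[\zeta_p]^\times$.

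If $\lambda$ is a nontrivial character of $\langle u\rangle$, then $e(\lambda)$ comes from the map $S^0\to S^\lambda$, and so is fixed by $\psi_\lambda$. As $e(\lambda)(u)\ne0$, this gives $r(\lambda)=1$. Thus $r(\xi)=1$ whenever $\dim\xi^u=0$, and (a) follows.

(b) This follows from (J1), because $\mathcal P^1$ multiplies the Thom class of $-\xi$ by $-w(\xi)$. ∎

Let $\mathbb C[V]$ be the permutation representation of $G$ on the affine plane, and let $\mathrm{St}$ be the Steinberg representation of $\Gamma$, of dimension $p$. Define virtual representations of dimensions $a$ and $b$ by
$$\xi_1=\mathbb C^a+\tfrac{p+1}2\bigl(p\cdot\mathrm{St}-\mathbb C[V]\bigr),\qquad \xi_2=\mathbb C[V]-\mathbb C^p .$$
Put $\tau=[G:P]^{-1}\mathrm{tr}_P^G$, and define $\alpha,\mu\in\ell^{2a}(BG)$ and $\beta\in\ell^{2b}(BG)$ by
$$\alpha=\tau\bigl(e(R_1)+e(R_2)\bigr),\qquad\beta=\tau\bigl(e(\gamma)^{p-1}+e(\lambda_1)^b\bigr),\qquad\mu=\kappa\,\tau\bigl(e(R_1)\bigr).$$
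By Lemma 1.1,
$$\hat\alpha|_P=f_1+f_2,\qquad \bar\beta|_P=g_0,\qquad \bar\mu|_P=\kappa f_1.$$

**Proposition 2.3.** *These classes satisfy*
$$\theta_{\xi_1}\alpha=0\qquad\text{and}\qquad\theta_{\xi_2}\beta=\mu\alpha .$$
*Moreover, $\mu|_H=0$ for each $H\le G$ with $p^2\nmid|H|$.*

*Proof.* Each cyclic subgroup of $P$ fixes a nonzero vector in $\lambda_1+\gamma$. So $e(R_1)$ vanishes on all such subgroups, and by the double coset formula so does $\mu$. The last statement follows by restriction to a Sylow $p$-subgroup of $H$. We check the two equations using Proposition 2.1.

**Step 1: characters.** A shear has $2p-1$ orbits on $V$ and a one-dimensional fixed space in $\mathrm{St}$. Any other element of order $p$ has $p$ orbits on $V$. Hence
$$\dim\xi_1^u=0\ \text{ if $u$ is a shear},\qquad\dim\xi_2^u=0\ \text{ if it is not.}$$

An element of $P$ which is not a shear has nonzero fixed vectors in both $R_1$ and $R_2$. A shear has them in both $\gamma$ and $\lambda_1$. The transfer induces characters, so $\alpha(u)=0$ unless $u$ is a shear, and $\beta(u)=0$ if $u$ is a shear. Also $\mu(u)=0$ for all $u$. By Lemma 2.2(a), both sides of both equations have zero character.

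**Step 2: centric subgroups.** The $(p-1)$st powers of all the linear forms in $y,z$ sum to zero. If $A\ne A_0$, then $\mathbb C[V]|_A$ is the regular representation, so $w(\mathbb C[V])|_A=0$.

The representation $\mathbb C[V]|_{A_0}$ contains once each character which is nontrivial on $Z$, and its other constituents are trivial. So $w(\mathbb C[V])|_{A_0}=-\sum_{i\in\mathbb F_p}(iy)^{p-1}=y^{p-1}$. The term $p\cdot\mathrm{St}$ contributes nothing to $w(\xi_1)$.

On $A\ne A_0$ we thus have $w(\xi_1)=w(\xi_2)=0$. Since $\mathcal P^1(y\tilde z)=0$, table (1) gives
$$\mathcal P^1\bar\alpha=0,\qquad\mathcal P^1\bar\beta=(y\tilde z)^{p-1}=f_1\bar\alpha .$$

On $A_0$ we have $w(\xi_1)=-\frac12y^{p-1}$ and $w(\xi_2)=y^{p-1}$. Since $a\equiv-\frac12\pmod p$,
$$\mathcal P^1\bar\alpha=a\,y^{a+p-1}=w(\xi_1)\bar\alpha,\qquad\mathcal P^1\bar\beta-w(\xi_2)\bar\beta=0=f_1\bar\alpha .$$

By Lemma 2.2(b), both equations hold in $H^*(A;\mathbb F_p)$ for all $A\in\mathcal A$. ∎

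## 3. Building and truncating a G-space: the finite complex

We first choose integral $k$-invariants. In positive degrees,
$$H^*(G;\mathbb Z)=H^*(G;\mathbb Z_p)\oplus H^*(\Gamma;\mathbb Z[1/p]).$$
Let $T_2$ be the Sylow 2-subgroup of $T$, and put $B=Z\rtimes T_2$. The Sylow subgroups of $B$ are cyclic, and its period $2|T_2|$ divides $2b$.

- Choose a finite $n$-dimensional Swan complex $E_1$ for $\Gamma$. Since $\hat\alpha|_U\ne0$, there is a class $f\in H^{2a}(G;\mathbb Z)$ whose $p$-component is a unit multiple of $\hat\alpha$, and such that $f|_\Gamma$ is the $k$-invariant of $E_1$.
- Choose a finite $m$-dimensional Swan complex for $B$. Since $\hat\beta|_Z\ne0$, its $k$-invariant extends to a class $g\in H^{2b}(G;\mathbb Z)$ whose $p$-component is a unit multiple of $\hat\beta$, and whose other component generates $H^{2b}(\Gamma;\mathbb Z[1/p])$.
- Let $E_2$ be an $m$-dimensional Swan complex for $\Gamma$, possibly infinite, whose $k$-invariant agrees with $g$ away from $p$.

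Given a map of $G$-spectra $x\colon S^0\to E$, let $\Pi(x)$ be the $G$-space of paths in $\Omega^\infty E$ from the base point to $x$. If $x$ is nonequivariantly null, its underlying space is $\Omega^{\infty+1}E$. For example, $\Pi(f)$ is a $K(\mathbb Z,n)$ on which $G$ acts with $k$-invariant $f$.

**Lemma 3.1.** *There is a $G$-space $Y$, with $G$-maps to $\Pi(\alpha)\times\Pi(\beta)$, to $\Pi(f)\times\Pi(g)$ and to $(E_1\times E_2)[1/p]$, which has the following properties.*

(a) *The map $Y\to\Pi(f)$ factors through a $G$-space $Y_1$. If $p^2\nmid|H|$, then $Y\to\Pi(g)$ factors through an $H$-space $Y_2$, and $Y\simeq Y_1\times Y_2$.*

(b) *The maps $Y_1\to\Pi(f)$ and $Y_2\to\Pi(g)$ are the first Postnikov sections, and the higher homotopy groups of $Y_1$ and $Y_2$ are finite.*

(c) *For generators $S^n\to Y_1$ and $S^m\to Y_2$, the groups $\pi_i(Y_1,S^n)$ and $\pi_i(Y_2,S^m)$ vanish for $i\le d$, except that $\pi_d(Y_1,S^n)\cong\mathbb Z/p$.*

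*Proof.* Since $2b+q=4a$, multiplication by $\mu$ is a $G$-map $\ell\wedge S^{\xi_1}\to\Sigma^q\ell\wedge S^{\xi_2}$. Let $W$ be the fibre of
$$\begin{pmatrix}\theta&0\\-\mu&\theta\end{pmatrix}\colon\ \ell\wedge(S^{\xi_1}\vee S^{\xi_2})\longrightarrow\Sigma^q\ell\wedge(S^{\xi_1}\vee S^{\xi_2}).$$
By Proposition 2.3, $(\alpha,\beta)$ lifts to a $G$-map $\varepsilon\colon S^0\to W$. This gives a map $\Pi(\varepsilon)\to\Pi(\alpha)\times\Pi(\beta)$.

We combine this with the other primes by Zabrodsky mixing. For a ring $R$, let $\Pi_R$ denote $\Pi(f)\times\Pi(g)$ formed with coefficients in $R$. Let $Y$ be the limit of the diagram of $G$-spaces
$$\Pi(\varepsilon)\longrightarrow\Pi_{\mathbb Z_p}\longleftarrow\Pi_{\mathbb Z}\longrightarrow\Pi_{\mathbb Z[1/p]}\longleftarrow(E_1\times E_2)[1/p].$$
The first map is induced by $\ell\to H\mathbb Z_p$, multiplied on the two factors by the units chosen above. The last map is the first Postnikov section on each factor.

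The matrix is triangular, so $W$ maps to $j\wedge S^{\xi_1}$. Taking first coordinates throughout the diagram defines $Y_1$. If $p^2\nmid|H|$, then $\mu|_H=0$, so over $BH$ the matrix is diagonal and the whole diagram is a product. This proves (a).

By construction, $Y_1$ is $(n-1)$-connected, $\pi_nY_1=\mathbb Z$, and
$$\pi_iY_1\cong\pi_{i-n}(j)\oplus\pi_i(S^n)[1/p]\qquad(i>n).$$
The same holds for $Y_2$ with $m$ in place of $n$. This proves (b).

By Serre's theorem on the double suspension, $\pi_i(S^{2k-1})$ is $p$-locally stable for $i<2pk-3$. Here $d<2pa-3$, because $2b+1<(p-1)(p^2-1)$. Also $n+(2b-2)=d-1$, while $m+(2b-2)>d$. So (c) follows from (J2). ∎

Let $C_f$ be the fibre of $f\colon\mathbb Z\to\mathbb Z[2a]$ in the derived category of $\mathbb ZG$. Equivalently, $C_f$ is the truncation of $C_*(\Pi(f))$ at degree $n$. Define $C_g$ likewise, and put $C=C_f\otimes C_g$. By Lemma 3.1 there is a map
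$$C_*(Y)\longrightarrow C\tag{3}$$
which is an isomorphism on $H_i$ for $i<d$ and onto on $H_d$. Recall that a complex is *perfect* if it is equivalent to a finite complex of finitely generated projective modules.

**Lemma 3.2.** *The complex $C$ is perfect, and its class in $\widetilde K_0(\mathbb ZG)$ is zero.*

*Proof.* On each elementary abelian $r$-subgroup of $G$, the classes $f,g$ generate an ideal of finite codimension in mod $r$ cohomology. For $r=p$ this follows from (1), and for $r\neq p$ from the choice of $f$. So $C$ is perfect over each such subgroup, and hence over $G$ by Chouinard's theorem (compare [BC]).

By Swan's induction theorem [Sw2], it suffices to show that the class of $C$ vanishes over each hyperelementary subgroup $H$.

**Step 1: $p^2\nmid|H|$.** If $H$ contains a shear, then $f$ restricts to a generator on each Sylow subgroup of $H$. Otherwise $g$ does. So one of $C_f,C_g$ is perfect over $H$; call it $D$. Then $C$ is the fibre of a map from $D$ to an even shift of $D$, so its class is zero.

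**Step 2: $p^2\mid|H|$.** The Sylow $p$-subgroup of $H$ is not cyclic. So $H$ is an extension of a normal cyclic $p'$-group $N$ by a $p$-group. Then $N$ centralizes $H\cap V\ne1$. A nontrivial $p'$-element of $\Gamma$ fixes no nonzero vector, so $N=1$. It therefore suffices to treat $H=P$.

Let $\mathcal S$ be the quotient of $D^b(\mathbb ZP)$ by the perfect complexes. This is the stable category of $\mathbb ZP$-lattices, and its morphism groups are unchanged by $p$-completion. Simple $\mathbb QP$-modules remain simple over $\mathbb Q_p$, so every $\mathbb Z_pP$-lattice is the completion of a $\mathbb ZP$-lattice. Hence idempotents split in $\mathcal S$.

For a map $\phi$ in $D^b(\mathbb ZP)$ with perfect cone, let $\chi(\phi)\in K_0(\mathbb ZP)$ be the class of the cone. This is additive under composition, and so extends to all isomorphisms of $\mathcal S$. It is also additive under direct sums and invariant under even shifts. We must show that $\chi$ vanishes on $f\colon C_g\to C_g[2a]$.

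We have $f|_P=sf_1+sf_2$ for a unit $s$. Each $sf_i$ is the Euler class of a representation $R_i'$, obtained from $R_i$ by replacing one linear constituent by its $s$th power. Now $f$ acts invertibly on $C_g$ in $\mathcal S$, and $f_1f_2=0$ by (2). So the maps $sf_if^{-1}$ are complementary idempotents. They give a splitting $C_g\cong M_1\oplus M_2$ in $\mathcal S$, where $M_i$ is a lattice on which $f$ acts as $sf_i$.

It follows that each complex $C_*(S(R_i'))\otimes M_i$ is perfect, where $S(R_i')$ is the unit sphere. It also follows that the class of $C$ is the sum of the classes of these two complexes.

Let $I$ be an isotropy group of $S(R_i')$. Over $I$, the lattice $M_i$ is a retract of $C_*(S(R_i'))\otimes M_i$, so it is projective. Hence $\mathbb Z[P/I]\otimes M_i$ is projective. The class of $C_*(S(R_i'))\otimes M_i$ is thus the alternating sum of these modules over the equivariant cells of $S(R_i')$.

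All fixed sets of $S(R_i')$ are odd-dimensional spheres or empty. So its Euler characteristic in the Burnside ring is zero, and the sum vanishes. ∎

**Theorem 3.3.** *There is a finite free $G$-complex $X\simeq S^n\times S^m$, with a $G$-map $X\to Y$ such that the composite $C_*(X)\to C$ is an equivalence.*

*Proof.* **Step 1: construction of $X$.** Choose a finite free $G$-complex $X_0$ of dimension $d-1$ with a $(d-1)$-connected $G$-map to $Y$. By (3), the cone of $C_*(X_0)\to C$ has a single nonzero homology group $N$. It lies in degree $d$, and there is an exact sequence
$$0\to H_d(C)\to N\to H_{d-1}(X_0)\to0 .$$
So $N$ is a lattice. By Lemma 3.2 it has finite projective dimension, hence is projective, and it is stably free. After attaching free orbits of $(d-1)$-spheres to $X_0$, we can assume that $N$ is free.

The map $\pi_d(Y,X_0)\cong H_d(Y,X_0)\to N$ is onto, again by (3). Lift a basis of $N$, and attach the corresponding free orbits of $d$-cells to $X_0$. The result is a simply connected complex $X$ with a map to $Y$, and $C_*(X)\to C$ is an equivalence.

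In particular, $H^*(X;\mathbb Z)$ has basis $1,u_1,u_2,u_1u_2$. Here $u_1$ and $u_2$ are pulled back from the fundamental classes of $\Pi(f)$ and $\Pi(g)$.

**Step 2: the homotopy type.** It suffices to lift $X\to Y_1\times Y_2$, nonequivariantly, to $S^n\times S^m$, since such a lift is a homology equivalence. By Lemma 3.1(c), the only obstruction is the pullback of a generator $o$ of $H^d(Y_1;\mathbb F_p)\cong\mathbb F_p$. Write this pullback as $t\,u_1u_2$ with $t\in\mathbb F_p$.

Compare the mod $p$ Serre spectral sequences of the Borel constructions of $X$ and $Y_1$ over $BV$. The space $Y_1$ has no cohomology in degrees $m,\dots,d-1$. So $o$ survives to the page $E_{n+1}$, and $d_{n+1}(o)=0$. For $X$, on the other hand, $d_{n+1}(u_1u_2)=\pm f|_V\cdot u_2\ne0$. By naturality, $t=0$. ∎

## 4. Actions on manifolds

The group $G$ acts trivially on $H_*(X)$, so $X/G$ is a finite oriented Poincaré complex of dimension $d$. We now apply surgery to it.

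**Lemma 4.1.** *The Spivak fibration of $X/G$ has a PL reduction.*

*Proof.* Let $F$ be the monoid of stable self-equivalences of spheres. The obstruction lies in the generalized cohomology group $[X/G,B(F/PL)]$. As in [MTW], the transfer shows that it suffices to prove, for each prime $r$, that it vanishes $r$-locally on $X/H$, where $H$ is a Sylow $r$-subgroup.

Suppose $r\ne p$. We can take $H\le\Gamma$. Then $H$ is cyclic or generalized quaternion, and acts freely and linearly on $S^n$ and on $S^m$. There are $H$-maps from these spheres to $E_1$ and $E_2$. Their degrees are prime to $r$, since all the $k$-invariants are generators.

Thus $X/H$ and the smooth manifold $(S^n\times S^m)/H$ both map to $(E_1\times E_2)[1/p]_{hH}$ by $r$-local homology equivalences. The $r$-local Spivak fibration is characterized by the reducibility of its Thom spectrum. So the two Spivak fibrations correspond, and the obstruction vanishes at $r$.

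Now let $r=p$ and $H=P$. By Sullivan's theorem [MM, Chapter 5], a spherical fibration has a PL reduction at an odd prime exactly when it is $KO$-orientable at that prime. So it suffices to lift the fundamental class of $X/P$ to $\ell_d(X/P)$.

Let $F_\alpha$ and $F_\beta$ be the fibres of $\alpha\colon\ell\to\Sigma^{2a}\ell$ and $\beta\colon\ell\to\Sigma^{2b}\ell$. The map $X\to\Pi(\alpha)\times\Pi(\beta)$ induces an equivariant map of $\ell$-modules
$$\ell\wedge X_+\longrightarrow F_\alpha\wedge_\ell F_\beta .$$
It is an equivalence, since it becomes one after applying $H\mathbb Z_p\wedge_\ell-$.

The maps $\Sigma^n\ell\to F_\alpha$ and $\Sigma^m\ell\to F_\beta$ now give an element of $\pi_d(\ell\wedge X_+)^{hP}$ which maps to a generator of $H_d(X;\mathbb Z_p)$. As $X$ is finite and free, the norm identifies $\pi_d(\ell\wedge X_+)^{hP}$ with $\ell_d(X/P)$. The transfer $H_d(X/P)\to H_d(X)$ is an isomorphism. So this element lifts a generator of $H_d(X/P;\mathbb Z_p)$. ∎

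The surgery obstruction is controlled by the 2-hyperelementary subgroups, which we describe next.

**Lemma 4.2.** *Let $H\le G$ be 2-hyperelementary. Then $f|_H$ or $g|_H$ is the $k$-invariant of a finite Swan complex.*

*Proof.* A $p'$-group of affine transformations over $\mathbb F_p$ has a fixed point. So if $p\nmid|H|$, then $H$ is conjugate into $\Gamma$, and we can use $f$. Otherwise $H=R\rtimes H'$, where $|R|=p$ and $H'$ is a $p'$-group. There are three cases.

If $R$ is generated by a shear, then $H'$ preserves the fixed line of $R$ and fixes a point on it. Again $H$ is conjugate into $\Gamma$.

If $R\le V$, then after conjugation $R=Z$ and $H'\le T$. The elements of odd order in $H$ commute, while $T$ acts faithfully on $Z$. So $H\le B$, and we can use $g$.

In the remaining case, we can assume that $R$ lies in $P$ but in neither $V$ nor $A_0$. Then $H$ normalizes $VR=P$. An involution in $N_G(P)$ acts on $P/Z$ with exactly two invariant lines, $V/Z$ and $A_0/Z$. So $H$ has odd order, and is cyclic. The class $g|_H$ is a generator, and is realized by a linear sphere. ∎

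We write $L_d(\mathbb ZH)$ for the oriented surgery group $L_d^h(\mathbb ZH)$. We write $\mathbb L_\bullet$ and $\mathbb L^\bullet$ for the periodic quadratic and symmetric $L$-spectra of $\mathbb Z$. The following results hold for any finite group $H$.

- **(L1)** $L_d(\mathbb ZH)$ has no odd torsion [W3], and restriction to the 2-hyperelementary subgroups is injective [D]. For $d\equiv2\pmod4$, one has $L_d(\mathbb Z[C_2])=L_d(\mathbb Z)=\mathbb Z/2$ [W2, §13A].
- **(L2)** For a $\mathbb ZH$-complex $D$, put $VQ^d(D)=H_d\bigl(((D\otimes D)^{hC_2})_{hH}\bigr)$. If $D$ is finite and free, this agrees with Ranicki's group $Q^d(D)$ after inverting 2. For an $H$-space $E$, the diagonal gives a natural map $H_d(E_{hH})\to VQ^d(C_*E)$. Applied to the fundamental class of a finite oriented Poincaré complex over $BH$, it defines the *visible signature*. This lies in the cobordism group $V^d(\mathbb ZH)$ of finite free Poincaré complexes with such a structure [We].
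- **(L3)** There is an exact sequence
$$H_d(BH;\mathbb L_\bullet)\to L_d(\mathbb ZH)\oplus H_d(BH;\mathbb L^\bullet)\to V^d(\mathbb ZH).$$
The surgery obstruction of a normal map is sent to the difference of the visible signatures of its source and target. The visible signature of a closed manifold comes from $H_d(BH;\mathbb L^\bullet)$ [We], [Ran].

**Lemma 4.3.** *Let $H\le G$ be 2-hyperelementary. The surgery obstruction of any degree one normal map from a closed manifold to $X/H$ lies in $L_d(\mathbb Z)\subseteq L_d(\mathbb ZH)$.*

*Proof.* **Step 1: the visible signature of $X/H$ is zero.** By Lemma 4.2, we can choose $(D,Y_i)$ to be $(C_f,Y_1)$ or $(C_g,Y_2)$ so that $D$ is, over $H$, the chain complex of a finite Swan complex. Consider the composite
$$\rho\colon C_*(X)\to C_*(Y_i)\to D,$$
and let $\phi\in VQ^d(C_*X)$ be the structure given by the fundamental class. By naturality, $\rho_*\phi$ is the image of an element of $H_d((Y_i)_{hH})$.

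The complex $D$ has dimension less than $d$. So by Lemma 3.1(c), $H_d((Y_i)_{hH})$ is zero if $i=2$, and is killed by $p$ if $i=1$. When $i=1$, we also have $VQ^d(D)[\frac12]=0$, because $d>2n$. In both cases $\rho_*\phi=0$.

Hence $\phi$ extends to the structure of a $(d+1)$-dimensional pair on $\rho$. Its duality map, followed by the boundary map, is
$$H^k(D)\xrightarrow{\ \rho^*\ }H^k(X)\cong H_{d-k}(X).$$
This is an isomorphism onto $\ker\rho_*$, and the boundary map identifies the homology of the cone of $\rho$ with $\ker\rho_*$. So the pair is a Poincaré pair, and is the required null-cobordism.

**Step 2: the image of assembly.** By Step 1 and (L3), the obstruction lies in the image of $H_d(BH;\mathbb L_\bullet)$. By (L1), we can localize at 2. There $\mathbb L_\bullet$ is a sum of Eilenberg–Mac Lane spectra, so that, naturally in $H$,
$$H_d(BH;\mathbb L_\bullet)_{(2)}\cong\bigoplus_{k\ge0}\bigl(H_{4k+2}(H;\mathbb Z_{(2)})\oplus H_{4k}(H;\mathbb Z/2)\bigr).$$

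If $|H|$ is odd, this comes from the trivial subgroup. Otherwise it comes from a Sylow 2-subgroup $H_2$, which is cyclic or generalized quaternion. Then $H_{4k+2}(H_2;\mathbb Z)=0$, and $H_{4k}(H_2;\mathbb Z/2)$ comes from the subgroup of order 2. So the obstruction is induced from $L_d(\mathbb Z[C_2])=L_d(\mathbb Z)$. ∎

**Theorem 4.4.** *The group $G=\mathrm{Qd}(p)$ acts freely and piecewise linearly on $S^n\times S^m$.*

*Proof.* By Lemma 4.1, there is a degree one normal map from a closed PL manifold to $X/G$. Let $\sigma\in L_d(\mathbb ZG)$ be its obstruction, and let $Q$ be a Sylow 2-subgroup of $G$.

By Lemma 4.3, $\sigma|_Q\in L_d(\mathbb Z)=\mathbb Z/2$. Connected sum with the Kervaire normal map changes $\sigma|_Q$ by $[G:Q]$ times the generator. This index is odd, so we can assume that $\sigma|_Q=0$.

Let $H$ be any 2-hyperelementary subgroup, with Sylow 2-subgroup $H_2$. Then $\sigma|_H\in L_d(\mathbb Z)$, and restriction from $H$ to $H_2$ is the identity on $L_d(\mathbb Z)$. Since $H_2$ is conjugate into $Q$, we get $\sigma|_H=0$. By (L1), $\sigma=0$.

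Thus $X/G$ is homotopy equivalent to a closed PL manifold $M$. The group $G$ acts freely on its universal cover $\widetilde M\simeq S^n\times S^m$.

Since $n$ and $m$ are odd, $\pi_n(F/PL)=\pi_m(F/PL)=0$. Also $\pi_d(F/PL)\to L_d(\mathbb Z)$ is an isomorphism, and $L_{d+1}(\mathbb Z)=0$. By the surgery exact sequence, $\widetilde M$ is PL homeomorphic to $S^n\times S^m$. ∎

The smallest example is the group $\mathrm{Qd}(3)$, of order 216, which acts freely on $S^7\times S^{11}$. Here the class $f\in H^8(G;\mathbb Z)$ is non-nilpotent on every elementary abelian subgroup of rank two. By [OY], it is therefore not the Euler class of any spherical fibration over $BG$. This is consistent with our construction, because $Y_1$ has the homology of $S^7$ only in degrees below 18, the dimension of the product.
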